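\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\NN}{\mathcal{N}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Sharp $L^p$ multipliers]{Sharp $L^p$ spectral multipliers associated with the Kohn Laplacian on the Heisenberg group and its products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{42B15, 43A80, 32W10}
\keywords{Kohn Laplacian, Heisenberg group, Bochner--Riesz means, Marcinkiewicz multiplier}

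\begin{abstract}
Let $\Box_b$ be the Kohn Laplacian on the boundary of the Siegel domain in $\C^2$, and let $\alpha=|1/p-1/2|$. For $\alpha\ge1/7$, we show that the critical Sobolev order in the H\"ormander multiplier theorem for $\Box_b$ on $L^p$ is $\max\{3\alpha,(5\alpha+1)/3\}$. The same holds for the sub-Laplacian, and for Marcinkiewicz multipliers on the Shilov boundary of a product of such domains. This determines the critical Bochner--Riesz index for $p\le14/9$ and $p\ge14/5$. The answer is the Euclidean one only when $\alpha\ge1/4$, and the Euclidean form of the Bochner--Riesz conjecture fails on every Heisenberg group.
\end{abstract}

\maketitle

\section{Introduction and statement of main results}

The boundary of $\{(z,w)\in\C^2:\Im w>|z|^2\}$ is the basic polynomial model in $\C^2$, and its Cartesian powers are the basic Shilov boundaries in the product theory of Nagel and Stein \cite{NS}. It may be identified with the Heisenberg group $\HH$, which is $\R^3$ with the product $(x,y,t)(x',y',t')=(x+x',y+y',t+t'+yx')$. Put
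\[
X=\partial_x+y\partial_t,\qquad Y=\partial_y,\qquad D_t=-i\partial_t,\qquad L=-X^2-Y^2 .
\]
Up to normalisation, the Kohn Laplacian is $\Box_b=(X+iY)^*(X+iY)=L-D_t$. We treat it together with the sub-Laplacian $L$ by fixing $a\in[-1,1]$ and setting $\LL=L-aD_t$.

Fix a nonzero $\psi\in C_c^\infty(0,\infty)$. For a function $m$ on $[0,\infty)$ that is bounded, and continuous on $(0,\infty)$, let
\[
\|m\|_\sigma=|m(0)|+\sup_{r>0}\|\psi\,m(r\,\cdot)\|_{W^{\sigma,2}(\R)} .
\]
Our aim is to find, for a given $p$, how large $\sigma$ must be in order that
\begin{equation}\label{MH}
\|m(\LL)\|_{L^p\to L^p}\le C\|m\|_\sigma .
\end{equation}
The Bochner--Riesz means $(1-\LL)_+^\delta$ are the main test case. We always write $\alpha=|1/p-1/2|$.

On boundaries of finite type in $\C^2$ with upper dimension $Q$, Street \cite{Str} proved a multiplier theorem of order $(Q+1)/2$. Chen, Cowling, Hu and Li \cite{CCHL} showed that Marcinkiewicz multipliers of order greater than $(Q+3)/2$ in each variable are singular integrals of Journ\'e type on the Shilov boundary, and asked how far the order may be lowered for $L^p$ boundedness. On $\HH$, where $Q=4$, the best order that serves for all $p$ at once is known for $L$. It is $3/2$, half the topological dimension, by Hebisch \cite{H} and M\"uller and Stein \cite{MS}; see \cite{MRS} for joint functions of $L$ and $D_t$.

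Less is known for a fixed $p$. The Euclidean conjecture in dimension three suggests the order $\max\{3\alpha,1/2\}$, and Martini, M\"uller and Nicolussi Golo \cite{MMN} showed that $\sigma\ge3\alpha$ is necessary for $L$. Interpolation from $p=1$ gives only $\sigma>2\alpha+1/2$; for early work on Riesz means, see \cite{Ma,Mu1}. The Fefferman--Stein method is not available, because the restriction theorem on $\HH$ holds only for $p=1$ \cite{Mu2}. For this reason the sharp results of Niedorf \cite{N} with $p>1$ need a centre of dimension at least two. Recently M\"uller, Niedorf, Seeger and Stovall \cite{MNSS} derived $p$-dependent multiplier and Bochner--Riesz theorems on Heisenberg groups from a square function estimate.

We show that the Euclidean prediction is correct for $\alpha\ge1/4$, and that a different exponent takes over below $1/4$. Define
\[
\sigma(p)=\begin{cases}
3\alpha&\text{if }1/4\le\alpha\le1/2,\\
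(5\alpha+1)/3&\text{if }1/7\le\alpha\le1/4,\\
(\alpha+1)/2&\text{if }0\le\alpha\le1/7.
\end{cases}
\]

\begin{theorem}\label{main}
Suppose that $1<p<\infty$.\\[2pt]
(i)\enspace If $\sigma>\sigma(p)$, then \eqref{MH} holds. In particular, $(1-\LL)_+^\delta$ is bounded on $L^p(\HH)$ when $\delta>\sigma(p)-1/2$.\\[2pt]
(ii)\enspace Suppose also that $p\le14/9$ or $p\ge14/5$. Then \eqref{MH} fails when $\sigma<\sigma(p)$, and $(1-\LL)_+^\delta$ is unbounded on $L^p(\HH)$ when $0\le\delta<\sigma(p)-1/2$.
\end{theorem}

To state the product version, let $\LL^{(1)},\dots,\LL^{(n)}$ be operators of the above kind on the factors of $\HH\times\dots\times\HH$. For $E\subseteq\{1,\dots,n\}$, let $m_E$ be obtained from $m$ by setting $\lambda_i=0$ for $i\notin E$. We assume that $m_E$ is continuous on $(0,\infty)^E$. The space $W^{(\sigma_i),2}(\R^E)$ is the Hilbert tensor product of the spaces $W^{\sigma_i,2}(\R)$, $i\in E$.

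\begin{theorem}\label{product}
Suppose that $1<p<\infty$ and that $\sigma_i>\sigma(p)$ for all $i$. If
\[
\sup_{r_i>0}\Bigl\|m_E\bigl((r_i\lambda_i)_{i\in E}\bigr)\prod_{i\in E}\psi(\lambda_i)\Bigr\|_{W^{(\sigma_i),2}(\R^E)}<\infty
\]
for every $E$, then $m(\LL^{(1)},\dots,\LL^{(n)})$ is bounded on $L^p(\HH\times\dots\times\HH)$. When $\alpha\ge1/7$, no $\sigma_i$ may be taken smaller than $\sigma(p)$.
\end{theorem}

The obstruction behind the middle exponent is present in every dimension.

\begin{theorem}\label{lower}
Let $L$ be the standard sub-Laplacian on the Heisenberg group $\HH_n$ of dimension $2n+1$, and let $\LL=L-aD_t$, where $|a|\le n$. If $1<p<\infty$ and \eqref{MH} holds, then
\[
\sigma\ge\max\Bigl\{(2n+1)\alpha,\ \frac{(2n+3)\alpha+1}{3}\Bigr\}.
\]
If $\delta\ge0$ and $(1-\LL)_+^\delta$ is bounded on $L^p(\HH_n)$, then the same inequality holds with $\delta+1/2$ in place of $\sigma$.
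\end{theorem}

Thus the Euclidean prediction fails on $\HH_n$ whenever $1/(4n+6)<\alpha<1/(4n)$. The reason is that geodesics with the same initial point and velocity, but different curvatures, remain for time $\theta$ in a plate of length $\theta$, width $\theta^2$ and height $\theta^3$. The number $2n+3$ also governs the contraction of measure along geodesics \cite{J}. Compression of geodesics is a familiar obstruction for variable coefficients \cite{BG}, and non-Euclidean conditions for Hermite expansions were found in \cite{LR}.

\begin{remark}
We do not settle the range $\alpha<1/7$. There the critical order lies between $\max\{1/2,(5\alpha+1)/3\}$ and $(\alpha+1)/2$, and these differ by at most $1/20$. We expect the lower bound to be the truth. Endpoint estimates are not considered.
\end{remark}

\begin{remark}
For the sub-Laplacian, Theorem \ref{main} overlaps with \cite{MNSS} in the range where the exponent is Euclidean, and we claim no priority for the values of $p$ treated there. We know of no earlier sharp result with $0<\alpha<1/4$.
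\end{remark}

The proof adapts several known devices: the broad--narrow method of Bourgain and Guth \cite{BG}, the bilinear $L^4$ argument of Fefferman and C\'ordoba \cite{Co}, and the counting of common tangents as in Kolasa and Wolff \cite{KW}. Our phase space norms are modelled on those of Smith \cite{Sm} and on the wave envelopes of \cite{GWZ}. The main new step is an $L^3$ estimate for waves whose rays rarely osculate (Lemmas \ref{select} and \ref{broad}). Long times are handled by transferring planar local smoothing through the periodic flow that underlies the Landau levels.

Section 2 collects the known results that we use. Section 3 treats a model propagator, and Section 4 deduces a square function estimate for $\LL$. The sufficient conditions are proved in Section 5, and the necessary conditions in Section 6.

The notation $A\lesssim B$ means that $A\le CB$, where $C$ does not depend on the functions or the scales involved, and $A\sim B$ means that $A\lesssim B\lesssim A$. The letter $M$ stands for an arbitrarily large exponent and $\epsilon$ for an arbitrarily small one; constants may depend on both.

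\section{Preliminaries}

The operators $\LL$ and $D_t$ commute, and where $D_t=\tau\ne0$, the eigenvalues of $\LL$ are
\begin{equation}\label{spec}
\lambda_k(\tau)=(2k+1)|\tau|-a\tau,\qquad k=0,1,2,\dots;
\end{equation}
see \cite{T}. Both operators are homogeneous of degree two under the dilations of $\HH$, and are invariant under rotations about the centre. The projection $\pi$ onto the kernel of $\LL$ is zero or a Szeg\H{o} projection, and so is bounded on $L^p$ for $1<p<\infty$. The wave equation for $\LL$ has finite propagation speed in the control distance \cite{Me,Str}.

If $G$ is a Schwartz function on $\R^2$, then the convolution kernel of $G(\LL,D_t)$ is a Schwartz function that depends continuously on $G$ \cite{V}. By \eqref{spec}, this applies to $\chi(\LL)$ for every $\chi\in C_c^\infty(0,\infty)$. Vector-valued Calder\'on--Zygmund theory then gives
\begin{equation}\label{LP}
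\Bigl\|\Bigl(\sum_{k\in\mathbb Z}|\chi(4^{-k}\LL)f|^2\Bigr)^{1/2}\Bigr\|_p\lesssim\|f\|_p,\qquad1<p<\infty .
\end{equation}
We shall use the Marcinkiewicz--Zygmund theorem, that linear $L^p$ estimates extend to functions with values in a Hilbert space.

The next result is a case of the local smoothing theorem in $2+1$ dimensions. It is due to Guth, Wang and Zhang \cite{GWZ} for the circular cone, and to Gao, Liu, Miao and Xi \cite{GLMX} for all phases with cinematic curvature.

\begin{theorem}\label{LS}
Let $G\in C_c^\infty((0,\infty)^2)$ and $M_s(\xi)=e^{is\sqrt{2\xi_1\xi_2}}G(\xi/K)$. If $2\le p\le4$ and $K,T\ge1$, then
\[
\frac1T\int_{-T}^T\|M_s(D)f\|_{L^p(\R^2)}^p\,ds\lesssim(KT)^\epsilon\|f\|_{L^p(\R^2)}^p .
\]
\end{theorem}

Finally we recall some semiclassical analysis, with parameter $1/K$. Identify $T^*\HH$ with $\HH\times\R^3$ by left translation, so that $\zeta=(\xi,\eta,\tau)$ lists the symbols of $-iX/K$, $-iY/K$ and $D_t/K$. Fix $\varphi_0\in C_c^\infty(\R^3)$ with $\|\varphi_0\|_2=1$. The wave packet transform
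\[
Wf(g,\zeta)=(2\pi)^{-3/2}K^{9/4}\int f(gw)\,\varphi_0(K^{1/2}w)\,e^{-iK\zeta\cdot w}\,dw
\]
is an isometry from $L^2(\HH)$ into $L^2(T^*\HH)$. For $G\in C_c^\infty(\R^2)$, the operator $G(K^{-2}\LL,K^{-1}D_t)$ is a function of the elliptic operator $K^{-2}(\LL+D_t^2)$ and of $K^{-1}D_t$. It is a left-invariant pseudodifferential operator with principal symbol $G(\xi^2+\eta^2,\tau)$. We need the standard theorem on propagation of wave packets over bounded times (see \cite{CR} and \cite[Chapters 11 and 14]{Z}) in the following form. It is uniform on $\HH$ by left-invariance.

\begin{theorem}\label{Egorov}
Let $G,q\in C_c^\infty(\R^2)$, with $q$ real, and let $A=(e^{isKq}G)(K^{-2}\LL,K^{-1}D_t)$, where $|s|\le C$. Then the kernel of $WAW^*$ is
\[
O\bigl(K^{-M}(1+\operatorname{dist}(g,g')+|\zeta|+|\zeta'|)^{-M}\bigr)
\]
unless $(g',\zeta')$ lies within $K^{\epsilon-1/2}$ of the support of $G(\xi^2+\eta^2,\tau)$, and $(g,\zeta)$ lies within $K^{\epsilon-1/2}$ of the image of $(g',\zeta')$ under the Hamilton flow of $q(\xi^2+\eta^2,\tau)$ at time $-s$. The same holds, with the identity in place of the flow, for compactly microlocalised pseudodifferential operators.
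\end{theorem}

\section{Estimates for a model propagator}

Let $h$ be a smooth real function on $\R$ with $h''\sim1$, whose higher derivatives are bounded. Let $\Lambda$ be a $\sigma$-finite measure space and $R$ a measurable function on $\Lambda$ with $R\sim K$. In this section functions take values in $L^2(\Lambda)$, whose norm is written $|\cdot|$, and operators that involve $R$ act at each point of $\Lambda$ separately. Define a unitary group on functions of $(y,t)\in\R^2$ by
\begin{equation}\label{U}
U(x)f(y,t)=\frac1{4\pi^2}\iint e^{i(y(\eta-x\tau)+t\tau)-iR\int_0^xh((\eta-s\tau)/R)\,ds}\,\widehat f(\eta,\tau)\,d\eta\,d\tau .
\end{equation}
We call $u(x)=U(x)f$ a \emph{solution}; it is annihilated by $D_x+yD_t+Rh(D_y/R)$. Frequencies will be measured in units of $R$.

A \emph{ray} is a solution $z(x)=(t_z(x),y_z(x),\eta_z(x),\tau_z)$ of the system
\[
t'=y,\qquad y'=h'(\eta),\qquad\eta'=-\tau,\qquad\tau'=0 .
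\]
We identify a ray with its value at any fixed time. Lebesgue measure $dz$ does not depend on this choice. For two rays, $\Delta t$, $\Delta y$, $\Delta\eta$ and $\Delta\tau$ denote the differences of their components.

\begin{lemma}\label{prop}
Suppose that $0<\ell\le1$ and $(K\ell)^{-1/2}\le b\lesssim1$. Let $z(0)=(t_0,y_0,\eta_0,\tau_0)$ and
\[
\widehat f(R\eta,R\tau)=e^{-iR(y_0\eta+t_0\tau)}\,G\bigl((\eta-\eta_0)/b,\ \ell(\tau-\tau_0)/b\bigr),
\]
where $G$ ranges over a bounded subset of $C_c^\infty(\R^2)$. Then, for $|x|\le\ell$,
\[
|U(x)f(y,t)|\lesssim\frac{K^2b^2}{\ell}\Bigl(1+\frac{|y-y_z(x)|}{\ell b}+\frac{|t-t_z(x)|}{\ell^2b}\Bigr)^{-M}.
\]
\end{lemma}

\begin{proof}
Use the arguments of $G$ as variables in \eqref{U}. The gradient of the phase at the origin is
$Rb\bigl(y-y_z(x),\ \ell^{-1}[t-t_z(x)-x(y-y_z(x))]\bigr)$.
All derivatives of order at least two are $O(K\ell b^2)$, and $K\ell b^2\ge1$. Now integrate by parts.
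\end{proof}

Put $\theta=K^{-1/3}$. Let $J\subseteq[0,1]$ be an interval with left endpoint $x_J$ and length $d\ge\theta$, and put $\rho=(Kd^3)^{-1/2}\le1$. Fix $\varphi$ with $\widehat\varphi\in C_c^\infty(\R^2)$ and $\|\varphi\|_2=1$. Let $\Phi^J_z$ be the solution whose value at time $x_J$ is
\[
\frac{R}{2\pi}\,\frac{K^{1/2}}{d}\,\varphi\Bigl(\frac{y-y_z(x_J)}{\rho d^2},\frac{t-t_z(x_J)}{\rho d^3}\Bigr)e^{iR(y\eta_z(x_J)+t\tau_z)},
\]
and let $E_J\Psi=\int\Psi(z)\Phi_z^J\,dz$. For each $x$, the map $\Psi\mapsto E_J\Psi(x)$ is the adjoint of an isometry. So $\|E_J\Psi(x)\|_2\le\|\Psi\|_2$, and every solution $u$ equals $E_J\Psi$, where $\Psi(z)=\langle u(x_J),\Phi_z^J(x_J)\rangle$ and $\|\Psi\|_2=\|u(x_J)\|_2$. For $x\in J$, the frequencies of $\Phi^J_z(x)$ are $(\eta_z(x)+O(\rho d),\tau_z+O(\rho))$, and by Lemma \ref{prop},
\begin{equation}\label{packet}
|\Phi_z^J(x,y,t)|\lesssim K^{3/2}d^{-1}\Bigl(1+\frac{|y-y_z(x)|}{\rho d^2}+\frac{|t-t_z(x)|}{\rho d^3}\Bigr)^{-M}.
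\end{equation}
We always write $d\nu=|\Psi|^2\,dz$. The goal of this section is the following estimate.

\begin{proposition}\label{model}
Let $J=[0,1]$, let $p=14/5$ or $p=4$, and let $\Psi$ be supported in a fixed bounded set. Then
\[
\|E_J\Psi\|_{L^p(J\times\R^2)}^p\lesssim K^{(2p-5)/3+\epsilon}\sum_r\sum_Br^{2-p}\,\nu(B)^{p/2},
\]
where $r$ runs over the dyadic numbers in $[K^{-1/2},1]$ and $B$ over a grid of cubes of side $r$.
\end{proposition}

We fix a large integer $\kappa$, on which constants may depend. We may assume that $K=\Gamma^{3\kappa}$, where $\Gamma$ is a large integer. We use the nested partitions of $[0,1]$ into intervals of length $\Gamma^{-j}$, $0\le j\le\kappa$. The $\Gamma$ intervals into which $J$ is divided are its \emph{children}. We write $A\lessapprox B$ if $A\lesssim\Gamma^{C'}B$, where $C'$ does not depend on $\kappa$.

Let $B_J(z,r)$ be the set of rays that differ from $z$ at time $x_J$ by
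\[
|\Delta t|+|\Delta y|+|\Delta\eta|+d|\Delta\tau|\le r .
\]
Using another time in $J$ changes the left-hand side by a bounded factor. We say that $\Psi$ is \emph{$J$-admissible} if it is supported in a fixed bounded set (which may depend on $j$) and
\begin{equation}\label{Frost}
\nu(B_J(z,r))\le r\min\{1,r/d\}\qquad\text{for all $z$ and all }r\ge\rho d .
\end{equation}
All rays considered below lie in such a bounded set. By dividing the range of $\tau$ into intervals of length $r/d$, we see that \eqref{Frost} implies
\begin{equation}\label{Frost2}
\nu\{z':|\Delta t(x)|+|\Delta y(x)|+|\Delta\eta(x)|\le r\}\lesssim r,\qquad x\in J,\quad r\ge\rho d .
\end{equation}
In particular, $\|\Psi\|_2\lesssim1$. Rapidly decreasing tails, cut off at $\Gamma$ times their natural scale, therefore contribute $O(K^{-M})\|\Psi\|_2^2$ to the integrals below. We call such terms negligible and omit them.

\begin{lemma}\label{child}
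Let $\Psi$ be $J$-admissible and $J'$ a child of $J$. There is $\Psi'$ such that $\|\Psi'\|_2\le\|\Psi\|_2$, the function $K^{-1/\kappa^2}\Psi'$ is $J'$-admissible, and
$\|E_J\Psi-E_{J'}\Psi'\|_{L^p(J'\times\R^2)}\lesssim K^{-M}\|\Psi\|_2$ for $p\ge2$.
\end{lemma}

\begin{proof}
Let $d'=|J'|$ and $\Psi'(z')=\langle E_J\Psi(x_{J'}),\Phi_{z'}^{J'}(x_{J'})\rangle$. By \eqref{packet} and the frequency supports, the kernel of the contraction $\Psi\mapsto\Psi'$ is negligible unless $z\in B_{J'}(z',K^\epsilon(Kd')^{-1/2})$. So we may truncate $\Psi'$ to a bounded set, and the error is as stated by Bernstein's inequality. Moreover, for $r\ge(Kd')^{-1/2}$,
\[
\int_{B_{J'}(z',r)}|\Psi'|^2\lesssim\nu\bigl(B_{J'}(z',CK^\epsilon r)\bigr)+K^{-M}.
\]
Finally, a ball $B_{J'}(z',r)$ meets the bounded set in a set covered by $O\bigl(\min\{1,r/d'\}/\min\{1,r/d\}\bigr)$ balls $B_J(\cdot,r)$. Apply \eqref{Frost} and take $\epsilon$ small.
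\end{proof}

Let $r$ be a half-integer power of $\Gamma$ in $[\rho d,1]$. For $x\in J$ and a child $J'$, define
\begin{gather*}
\TT_r(x,z)=\{z':|\Delta t(x)|\le\Gamma^2\rho d^3,\ |\Delta y(x)|\le\Gamma^2\rho d^2,\ |\Delta\eta(x)|\le\Gamma^2r\},\\
A_r^{J'}(z)=\int_{J'}\nu(\TT_r(x,z))\,dx .
\end{gather*}
This is the mass of the rays that nearly osculate $z$ during $J'$. It can be large, but only for a few children.

\begin{lemma}\label{select}
Suppose that $\theta<d\le1/\Gamma$ and that $\Psi$ is $J$-admissible. To each ray $z$ one may assign measurably a set $\EE(z)$ of $O(\log K)$ children of $J$ so that, for all $J'$ and $r$,
\[
\int_{\{z:\,J'\notin\EE(z)\}}A_r^{J'}(z)^2\,dz\lessapprox K^{-2}d\,\min\{d,r\}^2\,\|\Psi\|_2^2 .
\]
\end{lemma}

\begin{proof}
Write $x=x_J+ds$, where $0\le s\le1$, and put $F_{z,z'}(s)=d^{-3}(t_z-t_{z'})(x)$. Let $\|F\|$ be the $C^3[0,1]$ norm. For $F=F_{z,z'}$, the equations of the rays give
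\[
F'=d^{-2}\Delta y,\quad|F''|\sim d^{-1}|\Delta\eta|,\quad F'''=-h''(\eta_z)\Delta\tau+O(|\Delta\eta|),\quad|F''''|\lesssim d\|F\| .
\]
Hence $|F'''|\lesssim1$ and $\|F\|\sim d^{-3}|\Delta t|+d^{-2}|\Delta y|+d^{-1}|\Delta\eta|+|\Delta\tau|$ at any time in $J$. If $|s_1-s_2|\ge1/\Gamma$, then
\begin{equation}\label{Hermite}
\|F\|\lesssim\Gamma^3\max_{i=1,2}\bigl(|F(s_i)|+|F'(s_i)|\bigr).
\end{equation}
Indeed, divided differences at the nodes $s_1,s_1,s_2,s_2$ bound each of $F,\dots,F'''$ at some point by the right-hand side, and the contribution $O(d\|F\|)$ of $F''''$ may be absorbed.

Put $\beta=\min\{1,\Gamma^2r/d\}$. Split $\TT_r(x,z)$ into $O(\log K)$ sets $\TT_{r,\gamma}(x,z)$, according to the dyadic size $\gamma$ of $\beta+\|F_{z,z'}\|$, and split $A_r^{J'}=\sum_\gamma A_{r,\gamma}^{J'}$ correspondingly. We claim that, for distinct nonadjacent children $J_1$ and $J_2$,
\begin{equation}\label{pair}
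\int A_{r,\gamma}^{J_1}(z)A_{r,\gamma}^{J_2}(z)\,dz\lessapprox K^{-2}d^3\beta^2\|\Psi\|_2^2 .
\end{equation}
Given this, choose for each $(r,\gamma)$ a child that maximises $A_{r,\gamma}^{J'}(z)$, and let $\EE(z)$ consist of these children and their neighbours. If $J'\notin\EE(z)$, then $A_{r,\gamma}^{J'}(z)^2\le A_{r,\gamma}^{J'}(z)A_{r,\gamma}^{J_2}(z)$ for some $J_2$ that is not equal or adjacent to $J'$. The lemma follows by summing \eqref{pair}.

To prove \eqref{pair}, fix rays $z_1$ and $z_2$. Let $\Sigma$ be the set of $(s_1,s_2)$, with $x_i\in J_i$, for which there is a ray $z$ such that $z_i\in\TT_{r,\gamma}(x_i,z)$ for $i=1,2$. For fixed $(s_1,s_2)$, any two such rays satisfy $\|F_{z,z^*}\|\lessapprox\rho$, by \eqref{Hermite}. So these rays form a set of measure $\lessapprox\rho^4d^6=K^{-2}$. Also, $\Sigma$ is empty unless $z_2\in B_J(z_1,Cd\gamma)$, and this ball has mass $O(d\gamma\min\{1,\gamma\})$. As $dx_1\,dx_2=d^2\,ds_1\,ds_2$, it suffices to show that
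\begin{equation}\label{Sigma}
|\Sigma|\lessapprox\frac{\beta^2}{\gamma\min\{1,\gamma\}} .
\end{equation}
This is trivial when $\gamma\le\Gamma^4\beta$, so we assume otherwise. Write $F_i=F_{z,z_i}$.

\subsubsection*{Case 1} $\beta<1$. Then $F_i$, $F_i'$ and $F_i''$ are $O(\beta)$ at $s_i$. Hence $|F_i'''|\sim\gamma\lesssim1$ on $[0,1]$. Take a second point $(s_1^*,s_2^*)\in\Sigma$, with corresponding $z^*$ and $F_i^*$, and let $\delta=\max_i|s_i-s_i^*|$. The function $H=F_{z,z^*}$ equals $F_i-F_i^*$ for both values of $i$. By Taylor's theorem,
\[
|H(s_i)|+|H'(s_i)|\lesssim\beta+\gamma\delta^2,\qquad|H''(s_i)|\ge c\gamma|s_i-s_i^*|-C\beta .
\]
Now \eqref{Hermite} gives $\gamma\delta\lesssim\Gamma^3(\beta+\gamma\delta^2)$. Thus $\Sigma$ meets each square of side $c\Gamma^{-3}$ in a set of diameter $O(\Gamma^3\beta/\gamma)$, and \eqref{Sigma} follows.

\subsubsection*{Case 2} $\beta=1$. Then $F_i(s)=c_i(s-s_i)^2+O(\Gamma^2)$ in $C^1[0,1]$, where $|c_i|\sim\gamma$. The function $H=F_1-F_2=F_{z_2,z_1}$ does not depend on $z$, and
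\[
2H(s_1)-(s_1-s_2)H'(s_1)=O(\Gamma^2),\qquad|H'(s_1)|\gtrsim\gamma/\Gamma .
\]
So $s_1$ determines $s_2$ up to $O(\Gamma^3/\gamma)$, and again \eqref{Sigma} follows.
\end{proof}

The next lemma is a local bilinear estimate. Let $\theta\le\phi\le1/\Gamma$ and $(K\phi)^{-1/2}\le\ell\le\phi$. Tile the $(y,t)$ plane by rectangles $P$ of size $\ell\phi\times\ell^2\phi$. Let $\{\chi_P\}$ be a partition of unity formed by translates of a Schwartz function adapted to $P$, whose Fourier transform is supported in the dual rectangle.

\begin{lemma}\label{bilinear}
Let $u_1$ and $u_2$ be solutions whose frequencies at time $x_0$ satisfy $|\eta-\eta_i|\le C\phi$ and $|\tau|\le C$. Suppose that $C_1\phi\le|\eta_1-\eta_2|\lesssim\Gamma\phi$, where $C_1$ is large in terms of $C$. Then, for $2\le p\le4$ and up to an error $O(K^{-M})\sum_i\|u_i(x_0)\|_2^p$,
\[
\int_{|x-x_0|\le\ell}\int_{\R^2}(|u_1||u_2|)^{p/2}\lessapprox(\ell|P|)^{1-p/4}(K/\phi)^{p/4}\sum_{i,P}\|\chi_Pu_i(x_0)\|_2^p .
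\]
\end{lemma}

\begin{proof}
We may take $x_0=0$. We first show that
\begin{equation}\label{bil}
\int_{|x|\le\phi}\int_{\R^2}|u_1|^2|u_2|^2\lesssim(K/\phi)\,\|u_1(0)\|_2^2\,\|u_2(0)\|_2^2 .
\end{equation}
It is enough to treat scalar functions $f_i=u_i(0)$, with possibly different parameters $R_1$ and $R_2$. After the shear $t\mapsto t+xy$, the Fourier transform of $u_1u_2(x)$ at $(\bar\eta,\bar\tau)$ is a constant multiple of
\[
\iint e^{-iS(x,\eta,\tau)}\,\widehat f_1(\eta,\tau)\,\widehat f_2(\bar\eta-\eta,\bar\tau-\tau)\,d\eta\,d\tau,
\]
where
\[
\partial_\eta\partial_xS=h'\Bigl(\frac{\eta-x\tau}{R_1}\Bigr)-h'\Bigl(\frac{\bar\eta-\eta-x(\bar\tau-\tau)}{R_2}\Bigr).
\]
For $|x|\le2\phi$, this has constant sign and modulus $\gtrsim\phi$, and its derivatives in $x$ are bounded. Hence the integral of $e^{i(S(x,\eta,\tau)-S(x,\eta',\tau))}$ against a bump function of $x/\phi$ is $O(\phi(1+\phi^2|\eta-\eta'|)^{-2})$. By Schur's test, the $\eta$ integral defines an operator from $L^2_\eta$ to $L^2(|x|\le\phi)$ of norm $O(\phi^{-1/2})$. The Cauchy--Schwarz inequality in $\tau$, which ranges over an interval of length $O(K)$, and Plancherel's theorem give \eqref{bil}.

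Now put $u_{i,P}(x)=U(x)(\chi_Pu_i(0))$. These functions satisfy the same frequency hypotheses, with a larger $C$. By Lemma \ref{prop} with $b\sim\phi$, for $|x|\le\ell$ the function $u_{i,P}$ is negligible outside the $\Gamma$-fold dilate of $P$, moved along the ray that starts at its centre with frequency $(\eta_i,0)$. Each of these tubes has volume $\lessapprox\ell|P|$ and meets $\lessapprox1$ tubes of either family. Apply H\"older's inequality and \eqref{bil} to each pair of tubes that meet, and sum.
\end{proof}

\begin{lemma}\label{broad}
Let $\Psi$ be $J$-admissible.\\[2pt]
(i)\enspace Suppose that $\theta<d\le1/\Gamma$ and that $J'$ is a child of $J$. Let $\Psi^\circ$ be the restriction of $\Psi$ to $\{z:J'\notin\EE(z)\}$, and let $u=E_J\Psi^\circ$. Then
\[
\int_{J'}\int_{\R^2}|u|^3\lessapprox(K/d)^{1/4}\|\Psi\|_2^2,\qquad\int_{J'}\int_{\R^2}|u|^4\lessapprox K\|\Psi\|_2^2 .
\]
(ii)\enspace If $d=\theta$, then the second estimate holds with $J'=J$ and $\Psi^\circ=\Psi$.
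\end{lemma}

\begin{proof}
\emph{Step 1: angular decomposition.} Fix $x\in J'$. We construct nested partitions of the set of rays, starting with the trivial one. For $1\le j\le\kappa$, let $\phi=\Gamma^{-j}$, and let $I\subseteq J$ be the interval of length $\min\{\phi,d\}$ that contains $x$. Divide each piece of level $j-1$ according to which interval $\omega$, in a grid of length $\phi$, contains $\eta_z(x_I)$. This gives $O(\Gamma)$ pieces of level $j$. Two of them are \emph{separated} if their intervals $\omega$ are at least $2C_1\phi$ apart. The partition of level $j$ depends on $x$ only through $I$.

For a piece $\Omega$, put $u_\Omega=E_J(\Psi^\circ1_\Omega)$. At any point, consider the subpiece $\Omega_1$ of $\Omega$ with the largest $|u_{\Omega_1}|$. Either some $\Omega_2$ separated from $\Omega_1$ satisfies $|u_{\Omega_2}|\ge|u_{\Omega_1}|/\Gamma$, or else $|u_\Omega|\lesssim|u_{\Omega_1}|$. Iterating, we obtain
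\begin{equation}\label{BG}
|u|^p\lessapprox\sum_{\Omega\text{ of level }\kappa}|u_\Omega|^p+\sum_{j=1}^\kappa\ \sum_{\Omega_1,\Omega_2}(|u_{\Omega_1}||u_{\Omega_2}|)^{p/2},
\end{equation}
where $\Omega_1$ and $\Omega_2$ are separated pieces of level $j$ with the same parent. Since $\rho d\le\theta\le\phi$, Lemma \ref{bilinear} applies to each pair at any $x_0\in I$.

Put $w=(K\min\{\phi,d\})^{-1/2}$, so that $\rho d\le w\le\theta$. With $\varpi$ running over a grid of intervals of length $w$, define
\[
u_{\Omega,\varpi}(x)=E_J\bigl(\Psi^\circ1_\Omega1_{\{\eta_z(x)\in\varpi\}}\bigr)(x),\qquad S_\Omega^2=\sum_\varpi|u_{\Omega,\varpi}|^2 .
\]
At level $\kappa$ we have $|u_\Omega|\lesssim S_\Omega$, as only $O(1)$ intervals $\varpi$ occur.

For the pairs, take $\ell=(K\phi)^{-1/2}\le w$ in Lemma \ref{bilinear}. Then $K/\phi=\ell/|P|$. The frequencies of $\chi_Pu_{\Omega,\varpi}(x_0)$ lie within $O(w)$ of $\varpi$, so that $\|\chi_Pu_\Omega(x_0)\|_2\lesssim\|\chi_PS_\Omega(x_0)\|_2$. By H\"older's inequality, the right-hand side in Lemma \ref{bilinear} is $\lesssim\ell\sum_i\|S_{\Omega_i}(x_0)\|_p^p$. Averaging over $x_0\in I\cap J'$, an interval of length at least $\ell$, gives
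\begin{equation}\label{rsf}
\int_{I\cap J'}\int_{\R^2}(|u_{\Omega_1}||u_{\Omega_2}|)^{p/2}\lessapprox\sum_{i=1,2}\int_{I\cap J'}\int_{\R^2}S_{\Omega_i}^p .
\end{equation}

\emph{Step 2: the $L^3$ estimate.} Fix a level and a time $x$. Let $Q_z$ be the rectangle of size $\Gamma\rho d^2\times\Gamma\rho d^3$ centred at $(y_z(x),t_z(x))$, and let $\varpi(z)$ contain $\eta_z(x)$. Write $S_\Omega^3=\sum_\varpi S_\Omega|u_{\Omega,\varpi}|^2$, and bound one factor $|u_{\Omega,\varpi}|$ by \eqref{packet}. This gives
\[
\int_{\R^2}S_\Omega^3\lesssim K^{3/2}d^{-1}\int_\Omega|\Psi^\circ(z)|\,\|S_\Omega\|_{L^2(Q_z)}\,\|u_{\Omega,\varpi(z)}\|_{L^2(Q_z)}\,dz .
\]
Only rays in $\TT_\phi(x,z)$ contribute to the first norm, and only rays in $\TT_w(x,z)$ to the second. Since $E_J$ is a contraction at time $x$, the norms are at most $\nu(\TT_\phi(x,z))^{1/2}$ and $\nu(\TT_w(x,z))^{1/2}$. Sum over $\Omega$ and integrate over $x\in J'$. By H\"older's inequality and Lemma \ref{select},
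\begin{equation}\label{L3}
\begin{aligned}
\int_{J'}\sum_\Omega\int_{\R^2}S_\Omega^3&\lesssim K^{3/2}d^{-1}\int|\Psi^\circ|\,\bigl(A_\phi^{J'}A_w^{J'}\bigr)^{1/2}\,dz\\
&\lessapprox K^{3/2}d^{-1}\cdot K^{-1}d^{1/2}\bigl(w\min\{d,\phi\}\bigr)^{1/2}\|\Psi\|_2^2\le(K/d)^{1/4}\|\Psi\|_2^2 .
\end{aligned}
\end{equation}
With \eqref{BG} and \eqref{rsf}, this proves the first estimate.

\emph{Step 3: the $L^4$ estimate.} For pairs with $\phi\ge d$, use Lemma \ref{bilinear} with $\ell=d$ and $x_0=x_J$. By \eqref{packet} and \eqref{Frost2}, $\|\chi_Pu_\Omega(x_J)\|_2^2\lessapprox\phi$. Also $\sum_{\Omega,P}\|\chi_Pu_\Omega(x_J)\|_2^2\lesssim\|\Psi\|_2^2$. So these pairs contribute $\lessapprox K\|\Psi\|_2^2$.

In the remaining terms of \eqref{BG} we have $\phi\le d$. The rays with $\eta_z(x)\in\varpi$ that contribute at a given point form a set of measure $\lessapprox\rho^2d^5w$. By \eqref{packet}, the Cauchy--Schwarz inequality and \eqref{Frost2},
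\[
S_\Omega^2\lessapprox K^3d^{-2}\cdot\rho^2d^5w\cdot\phi=K^2w\phi\le K^{3/2}d^{1/2}.
\]
In case (i), combine this with \eqref{rsf} and \eqref{L3}. In case (ii), only the first sum in \eqref{BG} remains. There $S_\Omega^2\lessapprox K^{4/3}$, while $\sum_\Omega\int_J\int S_\Omega^2\le\theta\|\Psi\|_2^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
Let $C_j$ be the least constant such that
\[
\|E_J\Psi\|_{L^p(J\times\R^2)}^p\le C_j\|\Psi\|_2^2
\]
whenever $|J|=\Gamma^{-j}$ and $\Psi$ is $J$-admissible. The estimates of Lemma \ref{broad} give the bound $\lessapprox K^{(2p-5)/3}\|\Psi\|_2^2$ for $\int|u|^p$. This is immediate for $p=4$. For $p=14/5$, we combine them with $\int|u|^2\le d\|\Psi\|_2^2$ by H\"older's inequality, and obtain
\[
d^{1/5}\bigl((K/d)^{1/4}\bigr)^{4/5}=K^{1/5}\quad\text{in case (i)},\qquad\theta^{3/5}K^{2/5}=K^{1/5}\quad\text{in case (ii)}.
\]
In particular, $C_\kappa\lessapprox K^{(2p-5)/3}$.

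For $1\le j<\kappa$, write $\Psi=\Psi^\circ+\Psi1_{\{J'\in\EE(z)\}}$ on each child $J'$. Apply Lemma \ref{broad} to the first term and Lemma \ref{child} to the second. Since $\sum_{J'}\|\Psi1_{\{J'\in\EE(z)\}}\|_2^2\lesssim\log K\,\|\Psi\|_2^2$, we obtain
\[
C_j\lesssim K^{2/\kappa^2}\log K\;C_{j+1}+\Gamma^{C'}K^{(2p-5)/3}.
\]
Lemma \ref{child} alone gives $C_0\lesssim\Gamma K^{2/\kappa^2}C_1+1$. Iterating, and taking $\kappa$ large, we conclude that $C_0\lesssim K^{(2p-5)/3+\epsilon}$.

For general $\Psi$, let $b(z)=\sum_rr^{-2}\nu(B_J(z,r))$, so that $b\lesssim K\|\Psi\|_2^2$. Split $\Psi$ into its restrictions to the set where $b\le\|\Psi\|_2^2$ and to $O(\log K)$ sets where $b\sim b_0$, with $b_0\ge\|\Psi\|_2^2$. Each part becomes admissible when divided by $Cb_0^{1/2}$, where $b_0=\|\Psi\|_2^2$ for the first part. Hence
\[
\|E_J\Psi\|_p^p\lesssim(\log K)^p\,C_0\Bigl(\|\Psi\|_2^p+\int b^{p/2-1}\,d\nu\Bigr).
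\]
As $0<p/2-1\le1$, the last factor is bounded by a multiple of the sum in the statement.
\end{proof}

\section{Functional calculus}

For $\chi\in C_c^\infty(0,\infty)$ and dyadic $N\ge1$, define
\[
\GG_Nf=\Bigl(\frac1N\int_{-N}^N\bigl|e^{is\sqrt\LL}\chi(\LL)f\bigr|^2\,ds\Bigr)^{1/2}.
\]

\begin{proposition}\label{square}
If $2\le p\le\infty$, then $\|\GG_Nf\|_p\lesssim N^{\sigma(p)-1/2+\epsilon}\|f\|_p$.
\end{proposition}

The proof uses norms on phase space. Put $\mu_f(Q)=\int_Q|Wf|^2$. For $K^{-1/2}\le r\le1$, partition $\HH\times S^2$ into cells that are comparable to balls of radius $r$ in a left-invariant Riemannian metric. Regard the cells as conic subsets $Q$ of $T^*\HH$, and define
\[
\|f\|_{p,r}^p=r^{3-3p/2}\sum_Q\mu_f(Q)^{p/2},\qquad2\le p\le4 .
\]
Different partitions give equivalent norms, and norms with different $r$ agree up to a factor $K^C$. We use the same definition for Hilbert-valued $f$. The projection of $\mu_f$ to $\HH$ is an average of $|f|^2$ at scale $K^{-1/2}$. Summing over directions and using H\"older's inequality, we find that
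\begin{equation}\label{embed}
\|f\|_{p,r}\lesssim\|f\|_p .
\end{equation}

Let $\Pi=G(K^{-2}\LL,K^{-1}D_t)$, where $G\in C_c^\infty((0,\infty)\times\R)$. On the spectral subspace where $D_t>0$, let $\NN=\LL/(2D_t)$ and $\Theta(v)=e^{i(v_1\NN+v_2D_t)}$ for $v\in\R^2$.

\begin{lemma}\label{invariance}
If $|s|\le2$, then $\|e^{is\sqrt\LL}\Pi f\|_{p,r}\lesssim K^\epsilon\|f\|_{p,r}$. If $G$ is supported where $\tau>0$, then $\|\Theta(v)\Pi f\|_{p,r}\lesssim K^\epsilon\|f\|_{p,r}$, uniformly for all $v\in\R^2$.
\end{lemma}

\begin{proof}
By \eqref{spec}, $e^{2\pi i\NN}$ is a scalar, and $e^{iv_2D_t}$ is a left translation. So we may assume that $|v_1|\le2\pi$ and $v_2=0$. Both operators are then of the form $A$ in Theorem \ref{Egorov}, with Hamiltonians $(\xi^2+\eta^2)^{1/2}$ and $(\xi^2+\eta^2)/(2\tau)$ on the relevant set. These are left-invariant and homogeneous of degree one, so their flows induce uniformly bi-Lipschitz maps of the corresponding part of $\HH\times S^2$.

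Since $A$ is bounded on $L^2$, it follows that $\mu_{Af}(Q)\lesssim\sum\mu_f(Q')$ apart from an error term. Here $Q'$ runs over $O(K^{C\epsilon})$ cells, and each $Q'$ occurs for $O(K^{C\epsilon})$ cells $Q$. The error contributes $O(K^{-M})\|f\|_{p,r}$ to the norm.
\end{proof}

\begin{lemma}\label{unit}
If $p=14/5$ or $p=4$, then
\[
\Bigl\|\Bigl(\int_{-1}^1|e^{is\sqrt\LL}\Pi f|^2\,ds\Bigr)^{1/2}\Bigr\|_p^p\lesssim K^{(2p-5)/3+\epsilon}\sum_r\|f\|_{p,r}^p,
\]
where $r$ runs over the dyadic numbers in $[K^{-1/2},1]$.
\end{lemma}

\begin{proof}
Errors that are $O(K^{-M})\|f\|_{p,1}$ will be omitted. Take $\beta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and put $u_R=\widehat\beta(R-\sqrt\LL)\Pi f$. By Plancherel's theorem in $s$, it suffices to estimate $u=(u_R)$ in $L^p(\HH;L^2(dR))$. Only $R\sim K$ contributes.

Put $\tilde u_R=K^{-1}(\LL-R^2)u_R$. This is a sum of two terms of the same form as $u_R$, with $\beta'$ in place of $\beta$ and bounded coefficients. Plancherel's theorem, Minkowski's inequality and Lemma \ref{invariance} give
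\begin{equation}\label{uu}
\|u\|_{p,r}+\|\tilde u\|_{p,r}\lesssim K^\epsilon\|f\|_{p,r}.
\end{equation}
Similarly, each application of $K^{-2}(\LL-R^2)$ to $u_R$ gains a factor $K^{-1}$. By the usual elliptic argument, $Wu_R$ and $W\tilde u_R$ are therefore negligible outside the shell
\begin{equation}\label{shell}
|\xi^2+\eta^2-R^2/K^2|\le K^{\epsilon-1/2}.
\end{equation}

We cover $\HH$ by left translates of a small ball, and use rotations and a microlocal partition of unity. It then suffices to bound $v_R=B_Ru_R$ in terms of the cells over a fixed bounded set. Here $B_R$ is a bounded family of compactly microlocalised pseudodifferential operators, with kernels supported where $0<x<1$, and with symbols supported where $\xi\ge R/(2K)$ and $|\eta|\le R/(2K)$.

Choose $h$ as in Section 3 with $h(\eta)=-\sqrt{1-\eta^2}$ for $|\eta|\le3/4$. Writing $R'=R/K$, we have
\[
\xi^2+\eta^2-R'^2=\bigl(\xi+R'h(\eta/R')\bigr)\bigl(\xi-R'h(\eta/R')\bigr)
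\]
on the support of the symbol, and the second factor does not vanish there. The symbol calculus therefore gives
\[
\bigl(D_x+yD_t+Rh(D_y/R)\bigr)v_R=B_R'\tilde u_R+B_R''u_R=:F_R,
\]
where $B_R'$ and $B_R''$ are bounded families with the same microsupport as $B_R$. By Duhamel's formula and the Cauchy--Schwarz inequality,
\[
|v_R(x)|^2\le\int_0^1|U(x)U(-x')F_R(x')|^2\,dx',\qquad0\le x\le1 .
\]
Let $\Lambda$ be the set of pairs $(R,x')$, and write the solution $U(x)U(-x')F_R(x')$ as $E_{[0,1]}\Psi$. Up to a negligible error, $\Psi$ has bounded support, so Proposition \ref{model} applies.

It remains to estimate $\nu(B)$, where $B$ is a cube of side $r$ centred at a ray $z$. The map from $(F_R)$ to $\Psi1_B$ is a contraction in $L^2$. Each slice $x=x'$ of a wave packet on $\HH$ is a wave packet in $(y,t)$. So, by Lemma \ref{prop}, a packet at $(x_0,y_0,t_0;\zeta)$ contributes to $\Psi1_B$ only if $(t_0,y_0,\eta/R',\tau/R')$ lies within $K^\epsilon r$ of $z(x_0)$. On the shell \eqref{shell}, this determines the direction of $\zeta$ up to $O(K^\epsilon r)$, independently of $R$. Therefore
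\[
\nu(B)\lesssim\sum_Q\bigl(\mu_u(Q)+\mu_{\tilde u}(Q)\bigr),
\]
where the sum is over $O(K^{C\epsilon}/r)$ cells along $z$, and each cell occurs for $O(K^{C\epsilon})$ cubes. By H\"older's inequality,
\[
\sum_Br^{2-p}\nu(B)^{p/2}\lesssim K^{C\epsilon}r^{3-3p/2}\sum_Q\bigl(\mu_u(Q)+\mu_{\tilde u}(Q)\bigr)^{p/2},
\]
with $Q$ lying over a fixed bounded set. Sum over the translates and use \eqref{uu}.
\end{proof}

\begin{lemma}\label{long}
Suppose that $G$ is supported where $\tau\ne0$. If $2\le p\le4$ and $T\ge1$, then
\[
\frac1T\int_{-T}^T\|e^{is\sqrt\LL}\Pi f\|_{p,r}^p\,ds\lesssim(KT)^\epsilon\|f\|_{p,r}^p .
\]
\end{lemma}

\begin{proof}
We use the transference method of Coifman and Weiss \cite{CW}. The automorphism $(x,y,t)\mapsto(x,-y,-t)$ changes the signs of $D_t$ and $a$, so we may assume that $\tau>0$ on the support of $G$. Since $\LL=2\NN D_t$, we have $e^{is\sqrt\LL}\Pi=M_s(\NN,D_t)$, with $M_s$ as in Theorem \ref{LS} for another cutoff. Let $k_s$ be the convolution kernel of $M_s(D)$ on $\R^2$.

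Choose $\Pi'$ of the same kind as $\Pi$ such that $\Pi'\Pi=\Pi$, and put $\Phi(v)=\Theta(v)\Pi'f$. Then $\Theta(v)e^{is\sqrt\LL}\Pi f=(k_s*\Phi)(v)$. By Lemma \ref{invariance}, for all $v$,
\[
\|e^{is\sqrt\LL}\Pi f\|_{p,r}\lesssim K^\epsilon\|(k_s*\Phi)(v)\|_{p,r},\qquad\|\Phi(v)\|_{p,r}\lesssim K^\epsilon\|f\|_{p,r}.
\]
Average the $p$th power of the first inequality over $|v|\le A$ and $|s|\le T$. We may replace $\Phi$ by $\Phi_A=\Phi1_{\{|v|\le2A\}}$. The resulting error tends to zero as $A\to\infty$, because the $k_s$ form a bounded set of Schwartz functions. For each cell $Q$, apply Theorem \ref{LS} to the $L^2(Q)$-valued function $v\mapsto1_QW\Phi_A(v)$. Sum over $Q$, use the second inequality, and let $A\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{square}]
The function $\sigma(p)$ is affine in $1/p$ between consecutive members of the list $2$, $14/5$, $4$, $\infty$. By interpolation it suffices to treat these four exponents. The case $p=2$ follows from the spectral theorem.

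\subsubsection*{Case 1} $p=14/5$ or $p=4$. Here $p(\sigma(p)-1/2)=(2p-5)/3$. Split $\chi(\LL)$ smoothly into $O(\log 2N)$ pieces indexed by dyadic $K\in[1,N]$, with $|D_t|\sim1/K$ if $K<N$, and $|D_t|\lesssim1/N$ if $K=N$. After dilation by $K$, such a piece becomes an operator $\Pi$, and the time interval becomes $[-T,T]$, where $T=N/K$.

If $K=N$, use Lemma \ref{unit} and \eqref{embed}. Otherwise choose $\Pi'$ with $\Pi'\Pi=\Pi$, and note that
\[
\frac1T\int_{-T}^T|e^{is\sqrt\LL}\Pi f|^2\,ds\le\frac1T\int_{-T}^T\int_{-1}^1\bigl|e^{is'\sqrt\LL}\Pi'\bigl(e^{is\sqrt\LL}\Pi f\bigr)\bigr|^2\,ds'\,ds .
\]
By Jensen's inequality, Lemmas \ref{unit} and \ref{long}, and \eqref{embed}, the integral of the $(p/2)$th power of the left-hand side is $\lesssim K^{(2p-5)/3}N^\epsilon\|f\|_p^p$. Now sum over $K\le N$.

\subsubsection*{Case 2} $p=\infty$. We follow the argument of \cite{H}. By duality in $s$, it suffices to show that the kernel $k$ of $F(\sqrt\LL)\chi(\LL)$ satisfies $\|k\|_1\lesssim N^{3/2+\epsilon}\|F\|_2$ whenever $\widehat F$ is supported in $[-N,N]$. Write $F(\lambda)=F_1(\lambda)+\lambda F_2(\lambda)$, with $F_1$ and $F_2$ even. Finite propagation speed, and the rapid decay of the kernels of $\chi(\LL)$ and $\sqrt\LL\chi(\LL)$, show that the integral of $|k|$ outside a control ball $B$ of radius $CN$ is $O(\|F\|_2)$.

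Let $z=(x,y)$ and $H(\lambda)=F(\sqrt\lambda)\chi(\lambda)$. In exponential coordinates, the Fourier transform of $k$ in $t$ is $c|\tau|\sum_jH(\lambda_j(\tau))\,l_j(|\tau||z|^2/2)$, where the $l_j$ are the orthonormal Laguerre functions \cite{T}. Their three-term recurrence and interpolation give $\int_0^\infty r^\gamma|\sum c_jl_j(r)|^2\,dr\lesssim\sum(2j+1)^\gamma|c_j|^2$ for $0\le\gamma\le1$. Hence, if $0\le\gamma<1/2$,
\[
\int|z|^{2\gamma}|k|^2\lesssim\sum_j\int|H(\lambda_j(\tau))|^2\Bigl(\frac{2j+1}{|\tau|}\Bigr)^\gamma|\tau|\,d\tau\lesssim\sum_j(2j+1)^{2\gamma-2}\|F\|_2^2\lesssim\|F\|_2^2 .
\]
Since $\int_B|z|^{-2\gamma}\lesssim N^{4-2\gamma}$, the Cauchy--Schwarz inequality completes the proof when $\gamma$ is close to $1/2$.
\end{proof}

\section{Proof of the sufficient conditions}

We first combine the dyadic scales, by a sharp maximal function argument in the manner of Seeger \cite{Se}. Put $V_k(s)=e^{is2^{-k}\sqrt\LL}\chi(4^{-k}\LL)$ and
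\[
\mathcal S_\sigma f=\Bigl(\sum_{k\in\mathbb Z}\int_\R|V_k(s)f|^2\,(1+s^2)^{-\sigma}\,ds\Bigr)^{1/2}.
\]

\begin{lemma}\label{Stein}
If $2\le p<\infty$ and $\sigma>\sigma(p)$, then $\|\mathcal S_\sigma f\|_p\lesssim\|f\|_p$.
\end{lemma}

\begin{proof}
The case $p=2$ is clear, so suppose that $p>2$. Let $A_kf=(V_k(s)f)_{|s|\le N}$, with values in $L^2(ds/N)$. Since $\mathcal S_\sigma f\lesssim\sum_NN^{1/2-\sigma}(\sum_k|A_kf|^2)^{1/2}$, it suffices to prove that
\begin{equation}\label{allscales}
\Bigl\|\Bigl(\sum_k|A_kf|^2\Bigr)^{1/2}\Bigr\|_p\lesssim N^{\sigma(p)-1/2+\epsilon}\|f\|_p .
\end{equation}
We may take the sum to be finite. Choose $\tilde\chi\in C_c^\infty(0,\infty)$ equal to $1$ on the support of $\chi$. Proposition \ref{square}, homogeneity and \eqref{LP} give
\[
\bigl\|\sup_k|A_kf|\bigr\|_p\le\Bigl(\sum_k\|A_k\tilde\chi(4^{-k}\LL)f\|_p^p\Bigr)^{1/p}\lesssim N^{\sigma(p)-1/2+\epsilon}\|f\|_p .
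\]

Each Schwartz seminorm of the kernel of $A_0$ is bounded by a power of $N$. Let $\mathcal M$ be the Hardy--Littlewood maximal operator, and consider the mean oscillation of $(A_kf)_k$ over a control ball $B$ of radius $2^{-j}$. The indices $k<j-C\log2N$ contribute $O(\mathcal Mf)$, by the smoothness of the kernels. The indices $k>j+C\log2N$ contribute $O((\mathcal M|f|^2)^{1/2})$, by the $L^2$ estimate for $f1_{2B}$ and the decay of the kernels for the rest of $f$. The remaining indices contribute $O(\log2N)\,\mathcal M(\sup_k|A_kf|)$. The Fefferman--Stein inequality now gives \eqref{allscales}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}\,(i)]
By duality we may suppose that $p\ge2$. Different cutoffs $\psi$ give equivalent norms, so we may assume that $\sum_k\psi(4^{-k}\lambda)=1$ for $\lambda>0$. Choose $\chi$ equal to $1$ on the support of $\psi$, and put $F_k(\lambda)=\psi(\lambda^2)m(4^k\lambda^2)1_{\{\lambda>0\}}$. Then
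\[
m(\LL)f=m(0)\pi f+\sum_k\chi(4^{-k}\LL)f_k,\qquad f_k=\frac1{2\pi}\int\widehat F_k(s)\,V_k(s)f\,ds .
\]
As $\|F_k\|_{W^{\sigma,2}}\lesssim\|m\|_\sigma$, the Cauchy--Schwarz inequality gives $(\sum_k|f_k|^2)^{1/2}\lesssim\|m\|_\sigma\,\mathcal S_\sigma f$. The dual form of \eqref{LP} and Lemma \ref{Stein} prove \eqref{MH}. Finally, $\|(1-\cdot)_+^\delta\|_\sigma$ is finite when $\sigma<\delta+1/2$.
\end{proof}

\begin{proof}[\bf Proof of the first assertion of Theorem \ref{product}]
Again suppose that $p\ge2$. Write the identity on each factor as $\pi+(I-\pi)$. This splits the operator into terms indexed by the sets $E$. In each term the projections $\pi$ act on the factors outside $E$, and $m_E$ acts through the positive spectrum on the others.

The estimates in \eqref{LP} and Lemma \ref{Stein} are bounds for linear operators with values in Hilbert spaces. By the Marcinkiewicz--Zygmund and Fubini theorems, their tensor products over $i\in E$ are bounded too. The preceding proof now applies in the variables $\lambda_i$, $i\in E$, with the weight $\prod_{i\in E}(1+s_i^2)^{\sigma_i}$ in the Cauchy--Schwarz inequality.
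\end{proof}

\section{Proof of the necessary conditions}

Theorem \ref{main}\,(ii) is the case $n=1$ of Theorem \ref{lower}. The last assertion of Theorem \ref{product} follows from it by taking $m$ to depend on one variable only.

\begin{proof}[\bf Proof of Theorem \ref{lower}]
By duality we may suppose that $p\le2$. We use exponential coordinates $(z,t)\in\C^n\times\R$ on $\HH_n$, and write $\nabla$ for the left-invariant horizontal gradient. Let $\beta$ and $\chi$ be smooth bump functions, supported close to $1$ and to $0$ respectively, and equal to $1$ at those points. For large $R$, put
\[
F_R(\lambda)=\int\beta(s)e^{isR(\lambda-1)}\,ds,\qquad A=\chi(D_t/R)\,F_R(\LL/R^2).
\]
The first factor of $A$ is bounded on $L^p$ uniformly in $R$, and $\|F_R\|_\sigma\lesssim R^{\sigma-1/2}$. So \eqref{MH} implies that $\|A\|_{p\to p}\lesssim R^{\sigma-1/2}$.

If instead $(1-\LL)_+^\delta$ is bounded, then by homogeneity the operators $(1-\LL/r)_+^\delta$ are uniformly bounded. We have $F_R(\lambda)=\int_0^\infty(r-\lambda)_+^\delta\,R^{\delta+1}H(R(r-1))\,dr$ for $\lambda\ge0$, where $H$ is a multiple of the Weyl derivative of order $\delta+1$ of $u\mapsto\int\beta(s)e^{isu}\,ds$. This is a Schwartz function, because $\beta$ vanishes near $0$. Hence $\|A\|_{p\to p}\lesssim R^\delta$. In both cases it suffices to prove that
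\begin{equation}\label{low}
\|A\|_{p\to p}\gtrsim R^{(2n+1)\alpha-1/2}+R^{((2n+3)\alpha-1/2)/3}.
\end{equation}

By Mehler's formula \cite{T}, $Af(g)=\int f(w)k(w^{-1}g)\,dw$, where
\begin{gather*}
k(z,t)=cR^{n+1}\iint e^{iR\phi}\,\beta(s)\chi(\tau)e^{-ias\tau}\Bigl(\frac\tau{\sin s\tau}\Bigr)^n\,ds\,d\tau,\\
\phi=t\tau-s-\frac{\tau\cot s\tau}4|z|^2=t\tau-s-\frac{|z|^2}{4s}+\frac{s\tau^2|z|^2}{12}+O(\tau^4).
\end{gather*}
When $|z|=2$ and $t=0$, the phase has a nondegenerate critical point at $(s,\tau)=(1,0)$. By stationary phase, on a $U(n)$-invariant neighbourhood of this sphere,
\[
k(g)=R^ne^{iR\varphi(g)}\bigl(b(g)+O(R^{-1})\bigr),
\]
where $\varphi$ and $b$ are smooth and $U(n)$-invariant, and $b$ does not vanish. Direct computation gives $\partial_s\phi=|\nabla\phi|^2-1$, and likewise for the right-invariant gradient. Hence $\varphi_g(w)=\varphi(w^{-1}g)$ satisfies
\begin{equation}\label{eikonal}
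|\nabla_w\varphi_g(w)|=1
\end{equation}
for small $w$, and for $g$ in a slightly smaller invariant neighbourhood $O$.

Let $f$ be the characteristic function of the Euclidean ball of radius $c/R$ about the origin, with $c$ small. Then $|Af|\gtrsim R^{-n-1}$ on $O$, which gives the first term in \eqref{low}.

For the second, put $\theta=R^{-1/3}$, let $e$ be the first real basis vector of $\C^n$, and let
\[
P=\bigl\{(se,0)(z',t'):|s|\le c\theta,\ z'\perp e,\ |z'|\le c\theta^2,\ |t'|\le c\theta^3\bigr\},
\]
where orthogonality is in $\R^{2n}$. Then $|P|\sim\theta^{4n+2}$. Let $O'=\{g\in O:|\nabla\varphi_g(0)-e|\le\theta\}$. The map $g\mapsto\nabla\varphi_g(0)$ from $O$ to the unit sphere commutes with $U(n)$, and so $|O'|\sim\theta^{2n-1}$.

For $g\in O'$, we have $\nabla\varphi_g=e+O(\theta)$ on $P$. By \eqref{eikonal}, its component along $e$ is $1+O(\theta^2)$. Integrating first along $e$, then along $z'$ and then vertically, we obtain
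\[
\varphi_g(w)=\varphi_g(0)+s+O(c\theta^3),\qquad w=(se,0)(z',t')\in P .
\]
Let $f(w)=e^{-iRs}1_P(w)$. If $c$ is small, then $|Af|\gtrsim R^n|P|$ on $O'$. Therefore
\[
\|A\|_{p\to p}\gtrsim R^n|P|^{1/2-\alpha}|O'|^{1/2+\alpha}\sim R^n\theta^{3n+1/2-(2n+3)\alpha}=R^{((2n+3)\alpha-1/2)/3},
\]
which completes the proof of \eqref{low}.
\end{proof}

\end{document}
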